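# Inference in Persistent Panel Data Models with Interactive Fixed Effects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rate at which the autoregressive root $\rho\in[0,1]$ of a panel with interactive fixed effects can be learned when neither its distance from unity nor the strength of the factors is restricted. With $c=T(1-\rho)$, the optimal rate is
$$\frac{(1+c)^{3/2}}{T\sqrt N\,(c+N^{-1/4})}.$$
A single confidence set attains this rate at every root, provided that $T$ exceeds a multiple of the number of factors and $N$ exceeds a multiple of $\log T$. Under sign-symmetric errors, its coverage is guaranteed in finite samples. If the error variance may change over time, the optimal rate near unity deteriorates to $1/T$, however large $N$ is. The results extend to panels with staggered entry and attrition.

## 1 Introduction

Many outcomes studied with panel data, such as income, output, and prices, are highly persistent and respond unevenly to common shocks. Dynamic models with interactive fixed effects (IFE) are designed to separate these two features. The separation matters because half-lives and long-run effects depend on $1-\rho$, so that a small error in the autoregressive root $\rho$ can change the economic conclusion. It is also difficult, because the paths of persistent series resemble a factor structure even when no factor is present.

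Bai (2009) develops the least squares IFE estimator. Moon and Weidner (2015, 2017) allow for surplus factors and correct the Nickell (1981) bias caused by lagged outcomes. Czarnowske and Stammann (2020) and Su, Wang, and Wang (2026) carry the theory over to unbalanced panels. Bai (2023) derives the efficiency bound for a stationary root, and Bai and Mones (2026) study short panels at generic parameter values. These results require nondegenerate factors and are not uniform near unity. Norkutė and Westerlund (2021) allow near unit roots but retain a nondegenerate factor structure. Zhu (2019) and Armstrong, Weidner, and Zeleneev (2025) allow weak factors with exogenous regressors, and the latter leave lagged outcomes as an open problem. For additive effects, inference that remains valid at the unit root is available from Chao and Phillips (2019), Kruiniger (2025), and Andrews, Li, and Zheng (2026). For a single series, see Mikusheva (2007).

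The missing case is one that applied work encounters. In the simulations of Czarnowske and Stammann (2020) with 20 periods per unit, the bias-corrected 5% test rejects a true root of $0.9$ about 21% of the time, against 7–9% for a root of $0.3$. In their application to democracy and growth, the IFE estimates of persistence lie between $0.956$ and $0.973$ with about 50 years of data. The implied value of $T(1-\rho)$ is therefore roughly two or less.

Our contribution has five parts. First, we construct a confidence set for $\rho$ that needs only an upper bound on the number of factors. Factors, loadings, and initial conditions are otherwise arbitrary and may even depend on the errors. Second, we show that its length has the order displayed in the abstract. Third, we prove that no valid confidence set is shorter in order, at any root. As a consequence, no bias correction can make the classical Wald interval uniformly valid. Fourth, we show that variances that change over time destroy identification in a $1/T$ neighborhood of unity, and that our set attains this slower rate too. Fifth, we extend the results to unbalanced panels.

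Several ingredients have precedents. The exponent $1/4$ appears in unit root testing with incidental trends (Moon, Perron, and Phillips 2007) and in short panels with additive effects (Kruiniger 2013). For additive effects, Alvarez and Arellano (2022) and Kruiniger (2013) note that geometric variance paths can prevent identification at the unit root. Our algorithm draws on long differences (Hahn, Hausman, and Kuersteiner 2007), on the reduction to a few low-frequency observations (Müller and Watson 2008), and on sign randomization (Campbell and Dufour 1995; Lehmann and Romano 2005). Like Armstrong, Weidner, and Zeleneev (2025), we bound the influence of undetected factors. To our knowledge, the optimal rate over the whole range of roots with an unknown factor structure is new, as is any procedure that attains it.

Section 2 presents the model, the algorithm, and its properties. Section 3 gives the lower bounds. Section 4 treats unbalanced panels and related models, and Section 5 concludes. Proofs are in the Appendix.

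We write $\mu_j(\cdot)$ and $\sigma_j(\cdot)$ for the $j$-th largest eigenvalue and singular value. The spectral, Frobenius, and nuclear norms are $\|\cdot\|$, $\|\cdot\|_F$, and $\|\cdot\|_*$. Further, $\operatorname{sym}(X)=(X+X')/2$, $\iota_j$ is the $j$-th unit vector, and $J$ is the square matrix with ones directly below the diagonal and zeros elsewhere.

## 2 Estimation and Inference

### 2.1 Model, Assumptions, and Rate

We observe $y_{it}$ for $i=1,\ldots,N$ and $t=0,\ldots,T$, where
$$y_{it}=\rho\,y_{i(t-1)}+\lambda_i'f_t+e_{it},\qquad t\ge1,\quad \rho\in[0,1].\tag{1}$$
Let $\Gamma$ and $E$ be the $N\times T$ matrices with entries $\lambda_i'f_t$ and $e_{it}$, and let $y_0$ be the vector of initial conditions. Each result states which of the following assumptions it uses.

**Assumption 1 (Interactive Effects).** $\operatorname{rank}(\Gamma)\le R$ for a known integer $R\ge1$.

**Assumption 2 (Idiosyncratic Errors).** The $e_{it}$ are independent across $i$ and $t$ with mean zero. For constants $p\in(4,5)$ and $K<\infty$, and an unknown scale $\sigma>0$, we have $\mathbb Ee_{it}^2\ge\sigma^2$ and $\mathbb E|e_{it}|^p\le(K\sigma)^p$.

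**Assumption 3 (Stable Variances).** $\sum_i\mathbb Ee_{it}^2$ does not depend on $t$.

**Assumption 4 (Sign Symmetry).** Changing the signs of any fixed set of entries of $E$ leaves its distribution unchanged.

**Remark 1 (Assumptions).**

- Assumption 1 is the only restriction on $(\Gamma,y_0)$. Factors may be strong, weak, absent, or trending. Additive effects are included. Arbitrary contamination of the errors of $k$ units or periods is accommodated by raising $R$ by $k$.
- Assumption 3 allows heteroskedasticity across units. It affects the length of our confidence set, but not its coverage.
- Assumption 4 requires no moments and allows arbitrary volatility. If errors are independent and identically distributed within pairs of units, it holds for the within-pair differences, which again satisfy (1).

Let $c:=T(1-\rho)$ and
$$r_{NT}(\rho):=\frac{(1+c)^{3/2}}{T\sqrt N\,(c+N^{-1/4})}.\tag{2}$$
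Up to absolute constants, (2) consists of three regimes.

| Persistence | Order of $r_{NT}(\rho)$ |
|---|---|
| $c\ge1$ | $\sqrt{(1-\rho)/(NT)}$ |
| $N^{-1/4}\le c\le1$ | $1/\big(\sqrt N\,T^2(1-\rho)\big)$ |
| $c\le N^{-1/4}$ | $1/(N^{1/4}T)$ |

The first line is the rate of a Gaussian model without any unobserved effects. The other two lines show the cost of the factors.

### 2.2 Inference Algorithm

We invert tests of candidate roots $b$. Observing (1) only every $h$ periods gives a model of the same form with root $\rho^h$. We choose $h$ close to the memory length $1/(1-b)$ and test whether the resulting long differences are serially uncorrelated up to a matrix of low rank. To neutralize that matrix, we trim eigenvalues.

Set $a:=2R+2$. For a symmetric $n\times n$ matrix $H$ with $n>4a$, define
$$S_k(H):=\sum_{j=k+1}^{k+n-4a}\mu_j(H),\qquad 0\le k\le4a.$$
For an integer $d$ and $m=2d+1$, let $P_1$ and $P_2$ be the $m\times d$ matrices with $k$-th columns $\iota_{2k}$ and $\iota_{2k-1}+\iota_{2k+1}$, respectively. Fix an integer $M\ge16R+19$. Throughout this section, $T\ge M$ and $N>4a$.

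**Algorithm 1 (Confidence Set for $\rho$).** Given $\alpha\in(0,1)$ and $\tau\ge0$, let $Q=\lceil4/\alpha\rceil-1$. Set $G_0=I_N$. Independently of everything else, draw $N\times N$ diagonal matrices $G_1,\ldots,G_Q$ with independent uniform signs on the diagonal. For each $b\in[0,1]$:

**Step 1.** Let $h\in\{1,2,4,\ldots\}$ be the largest value with $h(1-b)\le1$ and $hM\le T$. Let $m=2d+1$ be the largest odd integer not exceeding $T/h$.

**Step 2.** Form the $N\times m$ matrix $Z$ with entries $y_{i(jh)}-b^hy_{i(jh-h)}$. Compute $\hat v=(Nm)^{-1}\sum_{j>R+1}\sigma_j(Z)^2$.

**Step 3.** For $q=0,\ldots,Q$, compute the *time version*
$$H_q=\operatorname{sym}(P_1'Z'G_qZP_2),$$
of dimension $n=d$. If $d>N$, also compute the *unit version*
$$H_q=\operatorname{sym}(ZP_1P_2'Z'G_q),$$
of dimension $n=N$.

**Step 4.** Reject $b$ if, for some computed version and some $s\in\{-1,1\}$,
$$S_{3a}(sH_0)>\max\Big\{\max_{1\le q\le Q}S_a(sH_q),\ \tau\hat v\big(\sqrt{Nd}+n\big)\Big\}.$$

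Return the set $\mathcal C_\tau$ of values that are not rejected.

The trace of $H_0$ is the pooled sum of products of adjacent long differences. The two different trimming indices in Step 4 allow for the largest displacement of the spectrum that the factors can cause. The algorithm requires only eigenvalue computations and a scan over a scalar.

### 2.3 Coverage and Length

**Theorem 1 (Coverage).** *Let Assumption 1 hold.*

*i) Under Assumption 4, $\Pr(\rho\in\mathcal C_\tau)\ge1-\alpha$ for every $\tau\ge0$.*

*ii) Under Assumption 2, $\Pr(\rho\notin\mathcal C_\tau)\le C(\tau^{-1}+N^{-1})$ for every $\tau>0$, where $C$ depends only on $(R,K,p)$.*

With symmetric errors one takes $\tau=0$, and no constant has to be calibrated. Otherwise, a sufficiently large fixed $\tau$ gives the nominal coverage for large $N$.

**Theorem 2 (Length).** *Let Assumptions 1 and 2 hold, and fix $\eta\in(0,1)$. There is a constant $C$, depending only on $(R,K,p,\alpha,M,\tau,\eta)$, such that the following bounds hold with probability at least $1-\eta$ whenever $N\ge C\log T$.*

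*i) Under Assumption 3, for every $\rho\in[0,1]$,*
$$\sup_{b\in\mathcal C_\tau}|b-\rho|\le C\,r_{NT}(\rho).$$

*ii) Without Assumption 3, there is $M_0=M_0(R,K)$ such that, if $M\ge M_0$,*
$$\sup_{b\in\mathcal C_\tau}|b-\rho|\le\begin{cases}C\sqrt{(1-\rho)/(NT)}&\text{if }c\ge M_0,\\ C/T&\text{if }c<M_0.\end{cases}$$

The bounds contain no logarithmic factor. They cover fixed $T$, proportional $N$ and $T$, and $T$ much larger than $N$. The algorithm is not told which regime applies.

**Remark 2 (Point Estimation).** The sets $\mathcal C_\tau$ increase with $\tau$. Let $\hat\tau=\inf\{\tau:\mathcal C_\tau\ne\emptyset\}$ and $\hat\rho=\inf\mathcal C_{\hat\tau+1}$, with $\hat\rho=0$ if all the sets are empty. If $\rho\in\mathcal C_\tau$, then $\hat\rho$ lies in the closure of $\mathcal C_{\tau+1}$. Theorems 1 ii) and 2 i) therefore give
$$\hat\rho-\rho=O_P(r_{NT}(\rho))\quad\text{as }N/\log T\to\infty,$$
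uniformly under Assumptions 1–3. Symmetry is not needed.

## 3 Limits to Inference

Let $\mathcal G$ be the class of distributions generated by (1) with nonrandom $(y_0,\Gamma)$, $\operatorname{rank}(\Gamma)\le R$, and independent $\mathcal N(0,\sigma^2)$ errors with unknown $\sigma$. Every member of $\mathcal G$ satisfies Assumptions 1–4 for a suitable $K$.

**Theorem 3 (Optimality).** *Let $T\ge4$ and $0<\kappa\le1/20$. Let $\mathbb P_0\in\mathcal G$ have root $\rho$, and suppose that the matrix $(y_0,\Gamma)$ has rank at most $R-1$. Then there are a root $\rho_1\in[0,1]$ and a mixture $\mathbb P_1$ of members of $\mathcal G$ with root $\rho_1$ such that*
$$|\rho_1-\rho|=\kappa\,r_{NT}(\rho)\qquad\text{and}\qquad \operatorname{TV}(\mathbb P_0,\mathbb P_1)\le4\kappa .$$
*If $c<1$, then $\rho_1<\rho$. Consequently:*

*i) Every confidence set with coverage at least $1-\alpha$ on $\mathcal G$ contains both $\rho$ and $\rho_1$ with $\mathbb P_0$-probability at least $1-2\alpha-4\kappa$.*

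*ii) Every estimator errs by at least $\kappa\,r_{NT}(\rho)/2$, with probability at least $1/2-2\kappa$, under $\mathbb P_0$ or under $\mathbb P_1$.*

The factors under $\mathbb P_0$ may be arbitrarily strong. The possibility of one further factor suffices for the bound. Near unity, lowering the root changes the covariance matrix of the quasi-differences, to first order, only by a change of scale and a matrix of rank one. An additional factor cancels that matrix, so only a second-order difference can be detected.

Theorems 2 and 3 also settle when the long-run multiplier $1/(1-\rho)$ can be learned. For $N\to\infty$, the ratio $r_{NT}(\rho)/(1-\rho)$ tends to zero if and only if
$$N^{1/4}\,T(1-\rho)\to\infty.$$
Under Assumptions 1–3 and $N/\log T\to\infty$, this is the exact condition for a uniformly valid interval for the multiplier to have vanishing relative length.

**Corollary 1 (Wald Intervals).** *Let $N\to\infty$ with $T\ge M$, and let $\mathbb P_0\in\mathcal G$ have $\rho=1$, $y_0=0$, and $\Gamma=0$. If an interval has length $o_P(N^{-1/4}T^{-1})$ under $\mathbb P_0$, its minimal coverage over $\mathcal G$ tends to zero. This applies to the Wald interval based on the classical standard error of the least squares IFE estimator with $R$ factors, however that interval is centered.*

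Our last lower bound shows that Assumption 3 cannot simply be dropped from Theorem 2 i).

**Theorem 4 (Time-Varying Variances).** *Let $0<\rho_1<\rho\le1$, $\omega=\rho\rho_1$, and $y_0=0$. For every $N$ and $T$, the following two models give the data the same distribution. In both, all errors and loadings are independent.*

*i) The root is $\rho$, $\Gamma=0$, and $e_{it}\sim\mathcal N(0,\omega^{t-1})$.*

*ii) The root is $\rho_1$, there is one factor $f_t=\rho^{t-1}$ with $\lambda_i\sim\mathcal N(0,1-\rho_1/\rho)$, and $e_{it}\sim\mathcal N\big(0,(\rho_1/\rho)\,\omega^{t-1}\big)$.*

Suppose that variances may change by a factor $V>1$ over the sample. Both models are then admissible when $\rho_1=V^{-1/(2T)}$ and $\rho\ge V^{-1/(4T)}$. Under the first model, every valid confidence set contains both roots with probability at least $1-2\alpha$. Its diameter is thus at least of order $1/T$, for every $N$. Together with Theorem 3, this shows that both rates in Theorem 2 ii) are optimal. The cutoff between them is determined only up to a constant factor in $c$.

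## 4 Unbalanced Panels and Related Models

*Entry and attrition.* Suppose that each unit is observed during a single spell of consecutive dates, and that at least a share $\pi>0$ of the $N(T+1)$ cells is observed. The pattern may depend on $\Gamma$ but is independent of $E$.

**Corollary 2 (Unbalanced Panels).** *Let $T_0=\lfloor\pi T/2\rfloor\ge M$ and $\pi N>8a$. Some window of $T_0+1$ consecutive dates is fully observed for $N_0\ge\pi N/2$ units. Theorems 1 and 2 hold for Algorithm 1 applied to this subpanel, with Assumption 3 imposed on the subpanel. Its rate satisfies $r_{N_0T_0}(\rho)\le C_\pi\,r_{NT}(\rho)$, and the lower bounds of Theorems 3 and 4 remain valid for any fixed pattern.*

The optimal rate is therefore unaffected by entry and attrition when $\pi$ is fixed.

*Regressors and further lags.* If a term $x_{it}'\beta$ is added to (1), a candidate $(b,\beta_0)$ can be tested by using
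$$\sum_{k=0}^{h-1}b^k\big(y_{i(jh-k)}-b\,y_{i(jh-k-1)}-x_{i(jh-k)}'\beta_0\big)$$
as the entries of $Z$. At the true parameters the regressors cancel. Theorem 1 thus holds for the joint confidence set, whatever the regressors are. We do not prove a length bound for this larger model.

## 5 Concluding Remarks

Unrestricted interactive effects leave the rate for the autoregressive root unchanged as long as $T(1-\rho)$ is bounded away from zero and variances are stable. Closer to unity, they slow it to $N^{-1/4}T^{-1}$. If variances may also drift, additional units cannot resolve the root beyond order $1/T$ in that region. One confidence set adapts to all these cases.

Our optimality statements concern rates in the first-order model. The trimming in Algorithm 1 is conservative, and we have not optimized its constants or evaluated it by simulation. Sharp constants, and length bounds with regressors or serially correlated errors, remain open.

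## A Appendix

### A.1 Derivation of Coverage and Length

The argument has six parts. *Part 1* removes the factors by a deterministic inequality. *Part 2* proves finite-sample coverage. *Part 3* bounds the noise and proves coverage without symmetry. *Part 4* bounds the signal from below. *Parts 5* and *6* exclude distant and nearby candidates, respectively.

The constant $C$ may change from line to line. In Parts 3 and 4 it depends only on $(R,K,p)$, and in Part 4 only on $(R,K)$. In Parts 5 and 6 it may depend on all quantities listed in Theorem 2. We repeatedly use
$$1-x^j\ge\tfrac12\min\{1,\,j(1-x)\},\qquad x\in[0,1].\tag{A.1}$$

***Part 1.*** Fix $b$ and the corresponding $(h,d,m)$. Since $T/h\ge M\ge8a+3$, we have $d>4a$ and $T/(3h)\le d\le T/(2h)$. Define
$$\varphi=\rho^h,\qquad\psi=b^h,\qquad\delta=\varphi-\psi,\qquad\theta=1-\varphi\psi,\qquad\ell=\min\{d,\,1/(1-\varphi)\}.$$
Then $|\delta|\le\theta\le1$ and $1-\varphi\le\min\{\theta,1/\ell\}$. Let
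$$\varepsilon_{ij}=\sum_{k=0}^{h-1}\rho^ke_{i(jh-k)},\qquad\xi_{ij}=\varphi\,\xi_{i(j-1)}+\varepsilon_{ij},\qquad\xi_{i0}=0.$$
Write $\varepsilon$ for the $N\times m$ matrix $(\varepsilon_{ij})$, and $\varepsilon_i'$ for its rows.

By iterating (1), each vector $(y_{i(jh)}-\xi_{ij})_{i\le N}$ is a linear combination of $y_0$ and the columns of $\Gamma$. Hence
$$Z=\bar Z+W,\qquad\operatorname{rank}(\bar Z)\le R+1,\qquad W=\varepsilon(I+\delta L)',\tag{A.2}$$
where $L=J(I-\varphi J)^{-1}$. In scalar form, $W_{ij}=\xi_{ij}-\psi\xi_{i(j-1)}=\varepsilon_{ij}+\delta\xi_{i(j-1)}$. We have $\|L\|\le3\ell$ and $\|L\|_F^2\le9d\ell$.

Let $\bar H_q$ be defined as $H_q$ with $W$ in place of $Z$. In the time version, their quadratic forms agree on $\{x:\bar ZP_1x=\bar ZP_2x=0\}$. In the unit version, they agree on $\{x:\bar Z'x=\bar Z'G_qx=0\}$. Both subspaces have codimension at most $a$. Cauchy's interlacing theorem (Horn and Johnson 2012, Section 4.3), applied to the common compression, gives for $s=\pm1$ and $0\le k\le3a$
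$$S_{k+a}(sH_q)\le S_k(s\bar H_q),\qquad S_{k+a}(s\bar H_q)\le S_k(sH_q).\tag{A.3}$$
These inequalities hold for every realization, so no distributional restriction on $(\Gamma,y_0)$ is needed.

Define $|X|_a:=|\operatorname{tr}X|+4a\|X\|$. Then $S_0(X)\le|X|_a$ and $S_{4a}(X)\ge\operatorname{tr}X-4a\|X\|$. Moreover, $S_{4a}(X)$ is the smallest trace of a compression of $X$ to dimension $n-4a$. It is therefore superadditive, monotone in the positive semidefinite order, and at least $-\|X\|_*$. By (A.3), $b$ is rejected whenever, for some version and some $s$,
$$S_{4a}(s\,\mathbb E\bar H_0)>|\bar H_0-\mathbb E\bar H_0|_a+\max_{q\ge1}|\bar H_q|_a+\tau\hat v\big(\sqrt{Nd}+n\big).\tag{A.4}$$

***Part 2.*** Let $b=\rho$, so that $W=\varepsilon$. In either version, $\bar H_q$ is a fixed function of $(\varepsilon P_1,\,G_q\varepsilon P_2)$. The matrices $\varepsilon P_1$ and $\varepsilon P_2$ involve disjoint sets of dates. Under Assumption 4, the pair $(\varepsilon P_1,\varepsilon P_2)$ thus has the same distribution as $(\varepsilon P_1,G\varepsilon P_2)$, where $G$ is a further independent sign matrix.

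The matrices $G_0G,\ldots,G_QG$ are independent and identically distributed. It follows that $\bar H_0,\ldots,\bar H_Q$ are exchangeable. By (A.3), rejection for a given version and sign implies
$$S_{2a}(s\bar H_0)>\max_{q\ge1}S_{2a}(s\bar H_q).$$
This event has probability at most $1/(Q+1)\le\alpha/4$. There are at most four combinations of version and sign, which proves Theorem 1 i).

***Part 3.*** From now on, Assumption 2 holds. The test is scale invariant, so for each $h$ we may divide the data by $\sigma(\sum_{k<h}\rho^{2k})^{1/2}$. The $\varepsilon_{ij}$ are then independent with mean zero and variances in $[1,K^2]$. By the Marcinkiewicz–Zygmund inequality, $\mathbb E|\varepsilon_{ij}|^p\le C$. Expanding fourth moments shows that, for nonrandom $\Omega$ and $U$ and all $i,i'$,
$$\operatorname{Var}(\varepsilon_i'\Omega\varepsilon_{i'})\le C\|\Omega\|_F^2,\qquad\mathbb E\|U'\varepsilon_i\|^4\le C\|U\|_F^4.\tag{A.5}$$

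Let $U_0=P_1$, $U_1=L'P_1$, $V_0=P_2$, and $V_1=L'P_2$. Then $\|U_u\|_F^2$ and $\|V_u\|_F^2$ are at most $Cd\ell^u$, and
$$\bar H_q=\sum_{u,v\in\{0,1\}}\delta^{u+v}H_q^{uv}.$$
Here $H_q^{uv}=\operatorname{sym}(U_u'\varepsilon'G_q\varepsilon V_v)$ in the time version and $H_q^{uv}=\operatorname{sym}(\varepsilon U_uV_v'\varepsilon'G_q)$ in the unit version. These matrices depend on $b$ only through $h$. Their traces are the same in both versions. Their means vanish if $q\ge1$ or $u=v=0$.

Put $\Delta_q^{uv}=H_q^{uv}-\mathbb EH_q^{uv}$. We claim that
$$\mathbb E|\Delta_q^{uv}|_a^2\le CNd^2\ell^{u+v}\qquad\text{(time version)},\tag{A.6}$$
$$\mathbb E|\Delta_q^{00}|_a\le C\big(\sqrt{Nd}+n\big)\qquad\text{(both versions)},\tag{A.7}$$
$$\mathbb E|\Delta_q^{uv}|_a^2\le CNd^2\qquad\text{(unit version, if }\ell\le8\text{ and }N<d).\tag{A.8}$$

For (A.6), note that $U_u'\varepsilon'G_q\varepsilon V_v$ is a sum over $i$ of independent matrices $\pm(U_u'\varepsilon_i)(V_v'\varepsilon_i)'$. The Frobenius norm and the absolute trace of each are at most $\|U_u'\varepsilon_i\|\,\|V_v'\varepsilon_i\|$. By (A.5), this product has second moment at most $Cd^2\ell^{u+v}$. Adding variances gives (A.6).

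For (A.7), the trace has second moment at most $CN\|P_1P_2'\|_F^2\le CNd$, because $P_1P_2'$ has zero diagonal. For the norm we use Theorem 1.1 of Vershynin (2011):

> If $X$ has $n_2$ columns and independent mean-zero entries with $p$-th absolute moments at most one, and $B$ is a conformable nonrandom matrix with $n_1$ rows, then $\mathbb E\|BX\|\le C_p\|B\|(\sqrt{n_1}+\sqrt{n_2})$.

Taking $B=I$ and applying this to the odd columns of $\varepsilon$ gives $\mathbb E\|\varepsilon P_2\|\le C(\sqrt N+\sqrt d)$. Now condition on $G_q$ and $\varepsilon P_2$, and apply the theorem to the independent matrix $\varepsilon P_1$ or its transpose. In both versions we obtain
$$\mathbb E\|H_q^{00}\|\le C\sqrt n\,(\sqrt N+\sqrt d).$$
This proves (A.7).

For (A.8), the trace is covered by (A.6). Let $X=\varepsilon U_uV_v'\varepsilon'$. Since $\ell\le8$, we have $\|U_uV_v'\|_F^2\le Cd$, so (A.5) gives $\mathbb E\|X-\mathbb EX\|_F^2\le CN^2d$. The matrix $\mathbb EX$ is diagonal with entries at most $Cd$ in absolute value. Since $\|\Delta_q^{uv}\|\le\|X-\mathbb EX\|_F+\|\mathbb EX\|$ for every $q$, (A.8) follows.

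Next, (A.2) implies
$$Nm\,\hat v\le\|W\|_F^2\le2\|\varepsilon\|_F^2+2\delta^2\|\varepsilon L'\|_F^2.$$
Both squared norms on the right are sums over independent units. By (A.5) and Chebyshev's inequality, with probability at least $1-C/N$,
$$\hat v\le C(1+\delta^2\ell)\quad\text{for all candidates }b\text{ with this }h.\tag{A.9}$$

We can now prove Theorem 1 ii). Let $b=\rho$. By (A.2), $Nm\,\hat v$ is at least the squared Frobenius distance from $\varepsilon$ to the matrices of rank at most $a$. Form $\lfloor m/(a+1)\rfloor$ disjoint groups $\varepsilon^{(k)}$ of $a+1$ columns each. A matrix of rank at most $a$ has rank at most $a$ on every group, so
$$Nm\,\hat v\ge\sum_k\mu_{a+1}\big(\varepsilon^{(k)\prime}\varepsilon^{(k)}\big)\ge\sum_k\Big(N-\big\|\varepsilon^{(k)\prime}\varepsilon^{(k)}-\mathbb E\,\varepsilon^{(k)\prime}\varepsilon^{(k)}\big\|_F\Big).$$
Each norm on the right has second moment at most $CN$. By Minkowski's and Chebyshev's inequalities, $\hat v\ge1/C$ with probability at least $1-C/N$.

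On that event, rejection implies $|\Delta_0^{00}|_a>\tau(\sqrt{Nd}+n)/C$ in some version, by (A.3). By (A.7) and Markov's inequality, this has probability at most $C/\tau$. Theorem 1 ii) follows.

***Part 4.*** Let $b\ne\rho$ and $s=\operatorname{sign}(\delta)$. We show that
$$S_{4a}(s\,\mathbb E\bar H_0)\ge C^{-1}N|\delta|\,\theta\,d\ell\tag{A.10}$$
in each of the following cases:

(a) the unit version;

(b) the time version, under Assumption 3;

(c) the time version, if $M\ge M_0$ and $c\ge M_0$;

(d) the time version, if $M\ge M_0$, $c<M_0$, and $T(1-b)\ge C_1$.

Here $M_0$ depends on $(R,K)$ and $C_1$ on $(R,K,M)$. In case (d) we also show that $\delta\ge1/4$.

*Case (a).* Let $v_{ij}=\mathbb E\xi_{ij}^2$. By (A.1), $v_{ij}\ge\sum_{k<j}\varphi^{2k}\ge\frac14\min\{j,1/(1-\varphi)\}$. Moreover, $\mathbb EW_{ij}W_{i(j+1)}=\delta(v_{ij}-\varphi\psi\,v_{i(j-1)})$. Since $v_{i0}=0$,
$$s\sum_{j=1}^{2d}\mathbb EW_{ij}W_{i(j+1)}\ge|\delta|\,\theta\sum_{j=1}^{2d}v_{ij}\ge C^{-1}|\delta|\,\theta\,d\ell.\tag{A.11}$$
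In the unit version, $s\,\mathbb E\bar H_0$ is diagonal, and its $i$-th entry is the left side of (A.11). As $N-4a\ge N/(4a+1)$, (A.10) follows.

*Case (b).* Let $g=(1,\varphi,\ldots,\varphi^{m-1})'$. For $j\le k$, the $(j,k)$ entries of both sides of
$$I+\varphi(L+L')=gg'+(1-\varphi^2)LL'$$
equal $\varphi^{k-j}$. Substituting this into $\varphi(I+\delta L)(I+\delta L)'$ yields the key identity
$$\varphi\,(I+\delta L)(I+\delta L)'=\psi I+\delta\,gg'+\delta\,(1-\varphi\psi)\,LL'.\tag{A.12}$$
Both sides are polynomial in $(\varphi,\psi)$. Hence (A.12) holds for all real $\varphi$ and $\psi$, with $\delta=\varphi-\psi$, and in every dimension.

Let $\gamma=(\varphi^{2k-2})_{k\le d}$, and define the $d\times d$ matrix $A=(I+J)(I-\varphi^2J)^{-1}$. Then $P_1'P_2=0$, $P_1'g=\varphi\gamma$, and $P_2'g=(1+\varphi^2)\gamma$. We also have
$$V_1'V_1=(1+\varphi^2)AA',\qquad U_1'V_1=\varphi AA'.\tag{A.13}$$

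To verify (A.13), consider one unit with innovations $\varepsilon_j$ of unit variance. The entries of $U_1'\varepsilon$ and $V_1'\varepsilon$ are $\xi_{2k-1}$ and $\xi_{2k-2}+\xi_{2k}$. The sequence $(\xi_{2k})$ is an autoregression with root $\varphi^2$ and innovations $\varphi\varepsilon_{2k-1}+\varepsilon_{2k}$. This gives the first equality. The second holds because
$$(1+\varphi^2)\,\xi_{2k-1}-\varphi(\xi_{2k-2}+\xi_{2k})=\varepsilon_{2k-1}-\varphi\varepsilon_{2k}$$
is uncorrelated with all those innovations.

Under Assumption 3, $\mathbb E\varepsilon'\varepsilon=N\bar vI$ for some $\bar v\ge1$. Combining (A.12) and (A.13), and using continuity at $\varphi=0$, gives
$$s\,\mathbb E\bar H_0=N\bar v\,|\delta|\,\big[(1+\varphi^2)\gamma\gamma'+\theta AA'\big].$$
It remains to prove
$$S_{4a}(AA')=\sum_{j>4a}\sigma_j(A)^2\ge C^{-1}d\ell.\tag{A.14}$$

If $d<32a+8$, this follows from $\|A^{-1}\|\le2d$. Suppose that $d\ge32a+8$. The $j$-th smallest singular value of $I-J$ is
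$$2\sin\frac{(2j-1)\pi}{4d+2}\le\frac{4j}{d}.$$
For $j\le d/4$, there is thus a $j$-dimensional space of vectors $w$ with $\|(I-J)w\|\le(4j/d)\|w\|\le\|w\|$. For such $w$, the vector $x=(I-\varphi^2J)w$ satisfies
$$\|Ax\|=\|2w-(I-J)w\|\ge\|w\|,\qquad\|x\|\le(4j/d+2/\ell)\|w\|.$$
Therefore $\sigma_j(A)\ge(4j/d+2/\ell)^{-1}$. Take $j=4a+\lceil d/(8\ell)\rceil$, which is at most $d/4$. Then $\sigma_j(A)\ge\ell/C$, so the sum in (A.14) has at least $d/(8\ell)$ terms of size at least $\ell^2/C$. This proves (A.14).

*Case (c).* Let $D=N^{-1}\mathbb E\varepsilon'\varepsilon$, which is diagonal with entries in $[1,K^2]$. Then $N^{-1}\mathbb E\bar H_0=\delta\Sigma_1+\delta^2\Sigma_2$, where
$$\Sigma_1=\operatorname{sym}(U_0'DV_1+U_1'DV_0),\qquad\Sigma_2=\operatorname{sym}(U_1'DV_1).$$
By (A.1), $d(1-\varphi)\ge\min\{M,c\}/6\ge M_0/6$. For $M_0\ge6$, it follows that $\ell=1/(1-\varphi)\le6d/M_0$ and $\theta\ell\ge1$. Hence
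$$\|\delta\Sigma_1+\delta^2\Sigma_2\|\le C|\delta|\ell(1+|\delta|\ell)\le C|\delta|\,\theta\,\ell^2.$$
The trace of $s\,\mathbb E\bar H_0$ is the sum over $i$ of the left side of (A.11). Thus
$$S_{4a}(s\,\mathbb E\bar H_0)\ge N|\delta|\,\theta\,\ell\,\big(C^{-1}d-Cd/M_0\big).$$
Choosing $M_0$ large gives (A.10).

*Case (d).* We have $T/h\ge T(1-b)\ge C_1$. If $C_1\ge2M$, the maximality of $h$ forces $h(1-b)>1/2$, so that $\psi\le e^{-1/2}$. On the other hand, $1-\varphi\le hM_0/T\le M_0/C_1$. For large $C_1$, we therefore have
$$\delta\ge1/4,\qquad d\ge C_1/3,\qquad\ell\ge d/M_0.$$
Decompose
$$\Sigma_2=\tfrac12V_1'DV_1+\operatorname{sym}\big((U_1-\tfrac12V_1)'DV_1\big).$$
The $k$-th row of $(U_1-\frac12V_1)'$ is $\frac12(\iota_{2k}-\iota_{2k+1})'(I-J)L$. Also, $(I-J)L=J[I-(1-\varphi)L]$ has norm at most two. Hence $\|U_1-\frac12V_1\|_F\le C\sqrt d$.

The inequality $\|XY\|_*\le\|X\|_F\|Y\|_F$ now bounds the nuclear norms of $\Sigma_1$ and of the last term of $\Sigma_2$ by $Cd^{3/2}$. By (A.13), $V_1'DV_1-AA'$ is positive semidefinite. Therefore (A.14) gives
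$$S_{4a}(\mathbb E\bar H_0)\ge N\big(C^{-1}d\ell-Cd^{3/2}\big).$$
Since $\ell\ge d/M_0$ and $d\ge C_1/3$, this proves (A.10) for large $C_1$.

***Part 5.*** There are at most $\log_2T$ possible values of $h$. Let $\nu>0$ be a small constant, chosen below. By (A.6), (A.9), and Chebyshev's inequality, the following event has probability at least $1-C\nu^{-2}(\log T)/N$: for every $h$, (A.9) holds and the time version satisfies
$$|\Delta_q^{uv}|_a\le\nu Nd\,\ell^{(u+v)/2}\quad\text{for all }q,u,v.$$
This probability is at least $1-\eta/2$ when $N/\log T$ is large enough. We work on this event.

Put $x=|\delta|\theta\ell$, so that $x\ge\delta^2\ell$. For large $N$, the right side of (A.4) is at most
$$2\nu Nd\,(1+|\delta|\sqrt\ell)^2+C\tau(1+\delta^2\ell)\big(\sqrt{Nd}+d\big)\le5\nu Nd\,(1+x).$$
Whenever (A.10) holds, the left side of (A.4) is at least $C^{-1}Ndx$. We choose $\nu$ so that every such candidate with $x\ge2^{-10}$ is rejected.

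In case (d), $x\ge1/16$, so all candidates with $T(1-b)\ge C_1$ are rejected. This proves the bound $C/T$ in Theorem 2 ii).

In the remaining cases (b) and (c), every $b\in\mathcal C_\tau$ satisfies $|\delta|<1/32$. We convert this into a bound on $|\rho-b|$ by means of
$$|\delta|\ge\tfrac18\min\{1,\,h|\rho-b|\}.\tag{A.15}$$
For $h=1$, (A.15) is immediate. For $h\ge2$, we have $b^h\ge(1-1/h)^h\ge1/4$. If $\rho\ge b$, then $\delta\ge hb^{h-1}(\rho-b)$. If $\rho<b$, then $|\delta|=b^h(1-(\rho/b)^h)$ and (A.1) applies. This proves (A.15).

It follows that $\Delta:=h|\rho-b|\le1/4$ for all $b\in\mathcal C_\tau$.

***Part 6.*** For $b\in\mathcal C_\tau$, Part 5 and the definition of $h$ imply $h(1-\rho)\le5/4$. They also imply that one of the following holds:

1. $2hM>T$, in which case $\ell\le d<M$.
2. $h(1-\rho)>1/4$, in which case (A.1) gives $\theta\ge1-\varphi\ge1/8$ and $\ell\le8$.

At most four powers of two with $hM\le T$ satisfy these conditions, and this set of values is nonrandom. For each of them, up to constant factors,
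$$h\asymp\frac{T}{1+c},\qquad d\asymp1+c,\qquad h(1-\rho)\asymp\frac{c}{1+c}.\tag{A.16}$$

For each of these values of $h$, use the version with $n=\min\{N,d\}$. In the first case this is the time version, because we may assume $N\ge M$. By (A.6)–(A.8) and Markov's inequality, with probability at least $1-\eta/2$ we have, for all these $h$ and all $q,u,v$,
$$|\Delta_q^{00}|_a\le C\sqrt{Nd},\qquad|\Delta_q^{uv}|_a\le C\sqrt N\,d.$$
By (A.9), $\hat v\le C$. A candidate that is not rejected must violate (A.4), so (A.10) yields
$$N|\delta|\,\theta\,d\le C\big(\sqrt{Nd}+|\delta|\sqrt N\,d\big).$$
In the first case, $d<M$, and the last term is at most $C\sqrt{Nd}$. In the second case, $\theta\ge1/8$, and the last term is absorbed by the left side for large $N$. In both cases,
$$|\delta|\,\theta\le C/\sqrt{Nd}.$$

By (A.15), $|\delta|\ge\Delta/8$. Since $1-\rho b\ge\max\{1-\rho,|\rho-b|\}$, (A.1) gives $\theta\ge\frac25\max\{h(1-\rho),\Delta\}$. Consequently,
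$$\Delta\cdot\max\{h(1-\rho),\Delta\}\le C/\sqrt{Nd}.$$
Inserting (A.16), we obtain
$$|\rho-b|\le C\,\frac{1+c}{T}\,\min\Big\{\frac{1}{(N(1+c))^{1/4}},\ \frac{(1+c)^{1/2}}{c\sqrt N}\Big\}\le C\,r_{NT}(\rho).$$
The two events used have joint probability at least $1-\eta$. This completes the proof of Theorem 2. ∎

### A.2 Derivation of Lower Bounds

***Proof of Theorem 3.*** Normalize $\sigma=1$. Under $\mathbb P_0$, write $y_{it}=\bar y_{it}+\xi_{it}$, where $\xi_{it}$ is the autoregression driven by the errors and started at zero. The nonrandom matrix $(\bar y_{it})_{t\ge0}$ has rank at most $R-1$.

Under any other root $\rho_1$, the same path $\bar y$ is generated by the interactive effects $\bar y_{it}-\rho_1\bar y_{i(t-1)}$. These also have rank at most $R-1$. We may therefore subtract $\bar y$ and assume that $y_0=0$ and $\Gamma=0$, with one factor still available. Let $\Delta=\kappa\,r_{NT}(\rho)$.

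Suppose first that $c\ge1$. Then $\Delta\le3\kappa\sqrt{(1-\rho)/(NT)}\le1/2$. Choose $\rho_1=\rho\pm\Delta$ in $[0,1]$, and let $\mathbb P_1$ have no factor and unit error variance. The Kullback–Leibler divergence is
$$\operatorname{KL}(\mathbb P_0,\mathbb P_1)=\frac{N\Delta^2}{2}\sum_{t=1}^T\mathbb E_0\,y_{1(t-1)}^2\le\frac{NT\Delta^2}{2(1-\rho)}\le\frac92\kappa^2.$$

Suppose next that $c<1$. Then $\rho>3/4$ and
$$T\Delta\le\frac{3\kappa}{\sqrt N\,(c+N^{-1/4})}.$$
Set $\rho_1=\rho-\Delta$, which exceeds $1/2$. Under $\mathbb P_1$, let the error variance be $\rho_1/\rho$. Add the factor $f_t=\rho^{t-1}$ with independent loadings $\lambda_i\sim\mathcal N(0,\Delta/\rho)$. Conditional on the loadings, this distribution belongs to $\mathcal G$.

Let $y_i=(y_{i1},\ldots,y_{iT})'$ and $u_i=(I-\rho J)y_i$. Under $\mathbb P_0$, the $u_i$ are independent $\mathcal N(0,I)$. Under $\mathbb P_1$,
$$u_i=(I+\delta L)(e_i+\lambda_if),$$
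where $\delta=-\Delta$, and $L$ and $g$ are formed with $\varphi=\rho_1$ in dimension $T$. Since $I+\delta L=(I-\rho J)(I-\rho_1J)^{-1}$ and $f=(I-\rho J)^{-1}\iota_1$, we have $(I+\delta L)f=g$. Apply (A.12) with $\psi=\rho$. The terms in $gg'$ cancel, and
$$\operatorname{Cov}_1(u_i)=I-X,\qquad X=\frac{\Delta(1-\rho\rho_1)}{\rho}\,LL'.$$

Using $\|LL'\|_F\le T^2/2$ and $1-\rho\rho_1\le2(1-\rho)+\Delta$, we find
$$\|X\|_F\le T\Delta\,(2c+T\Delta)\le\frac{6\kappa+9\kappa^2}{\sqrt N}\le\frac{7\kappa}{\sqrt N}\le\frac12.$$
Since $-x-\log(1-x)\le x^2$ on $[0,1/2]$,
$$\operatorname{KL}(\mathbb P_1,\mathbb P_0)\le\tfrac N2\|X\|_F^2\le25\kappa^2.$$

In both cases, Pinsker's inequality gives $\operatorname{TV}(\mathbb P_0,\mathbb P_1)\le4\kappa$. A valid confidence set covers $\rho_1$ with probability at least $1-\alpha$ under the mixture $\mathbb P_1$. It therefore covers $\rho_1$ with probability at least $1-\alpha-4\kappa$ under $\mathbb P_0$, which gives i). Statement ii) follows because no estimate is within less than $\Delta/2$ of both roots. ∎

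***Proof of Theorem 4.*** Let $\Omega=\operatorname{diag}(\omega^{t-1})_{t\le T}$ and $u_i=(I-\rho J)y_i$. In the first model, $u_i\sim\mathcal N(0,\Omega)$. In the second,
$$u_i=Be_i+\lambda_i\tilde g,\qquad B=(I-\rho J)(I-\rho_1J)^{-1},\qquad\tilde g=(\rho_1^{t-1})_{t\le T}.$$
Since $\Omega^{-1/2}J\Omega^{1/2}=\omega^{-1/2}J$, we have
$$\Omega^{-1/2}B\,\Omega^{1/2}=(I-\psi J)(I-\varphi J)^{-1},\qquad\varphi=\rho_1/\sqrt\omega,\quad\psi=\rho/\sqrt\omega.$$
Here $\varphi\psi=1$, so the last term of (A.12) vanishes. Also, $\Omega^{1/2}g=\tilde g$. It follows that
$$(\rho_1/\rho)\,B\Omega B'=\Omega-(1-\rho_1/\rho)\,\tilde g\tilde g'.$$
Adding the variance of $\lambda_i\tilde g$ gives $\operatorname{Cov}(u_i)=\Omega$. In both models the $u_i$ are independent centered Gaussian vectors, so the two distributions coincide. ∎

### A.3 Derivation of Corollaries

***Proof of Corollary 1.*** Note that $r_{NT}(1)=N^{-1/4}T^{-1}$. Fix an integer $k\ge20$, and apply Theorem 3 with $\kappa=j/k^2$ for $j=1,\ldots,k$. This gives $k$ roots spaced $r_{NT}(1)/k^2$ apart. Each has a mixture within total variation $4/k$ of $\mathbb P_0$.

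With $\mathbb P_0$-probability tending to one, the interval contains at most one of these roots. Some root is therefore covered with probability at most $1/k+o(1)$ under $\mathbb P_0$, and at most $5/k+o(1)$ under its own mixture. Since $k$ is arbitrary, the minimal coverage tends to zero.

The classical standard error is $\hat\sigma/\|\mathbb M_{\hat\Lambda}Y_{-1}\mathbb M_{\hat F}\|_F$. Here $Y_{-1}$ is the matrix of lagged outcomes, $\mathbb M$ denotes the projection off the estimated loadings or factors, and $\hat\sigma^2$ is the minimized mean squared residual. Under $\mathbb P_0$, $\hat\sigma^2\le\|E\|_F^2/(NT)=O_P(1)$.

The two projections change $Y_{-1}$ by a matrix of rank at most $2R$. The denominator is thus at least $\sigma_{2R+1}(Y_{-1})$. Moreover, $Y_{-1}=EL'$ with $L=J(I-J)^{-1}$, and the formula for the singular values of $I-J$ in Part 4 gives $\sigma_{2R+1}(L)\ge T/C$.

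Restricting $E$ to the leading $2R+1$ left singular vectors of $L'$ gives an $N\times(2R+1)$ Gaussian matrix. Its smallest singular value exceeds $\sigma\sqrt N/2$ with probability tending to one. Hence the standard error is $O_P(N^{-1/2}T^{-1})$, and the first claim applies. ∎

***Proof of Corollary 2.*** A unit with $n_i$ observed dates covers $(n_i-T_0)_+$ windows of length $T_0+1$. The total over all units is at least
$$\pi N(T+1)-NT_0\ge\pi N(T+1)/2.$$
There are at most $T+1$ windows, so one of them is covered by at least $\pi N/2$ units.

Conditioning on the pattern does not change the distribution of $E$. The subpanel therefore satisfies the same assumptions, with its first date as the unrestricted initial condition. The comparison of rates follows from (2), since $\pi N/2\le N_0\le N$ and $\pi T/4\le T_0\le T$. Finally, deleting observations cannot increase total variation distance, so Theorems 3 and 4 continue to apply. ∎
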